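\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title[The round sphere and higher eigenvalues]{The round sphere maximizes higher Laplace eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $l\ge2$, and let $k_l$ be the first index at which $l(l+n-1)$ occurs in the spectrum of the round sphere $\Sp^n$. We prove that, for $n$ large enough, the round metric is the unique maximizer of $\lambda_{k_l}$ among conformal metrics of the same volume, up to conformal diffeomorphisms. We also prove that, in every dimension $n\ge3$, the conformal eigenvalues obey a Weyl law whose constant depends neither on the manifold nor on the conformal class.
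\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $0=\lambda_0(g)<\lambda_1(g)\le\cdots$ be the eigenvalues of its nonnegative Laplacian $\Delta_g$. Its conformal eigenvalues are
$$\Lambda_k(M,[g])=\sup_{g'\in[g]}\lambda_k(g')\vol(g')^{2/n}.$$
We write $g_0$ for the round metric of $\Sp^n$, $\omega_n$ for its volume, and $\Lambda_k(\Sp^n)$ for $\Lambda_k(\Sp^n,[g_0])$.

Korevaar \cite{Ko} proved that $\Lambda_k(M,[g])\le C(M,[g])k^{2/n}$, and Hassannezhad \cite{Ha} obtained such a bound with a dimensional coefficient and an additive term. In the other direction, Colbois and El Soufi \cite{CE} proved that
\begin{equation}\label{CE}
\Lambda_k(M,[g])\ge\Lambda_k(\Sp^n)\ge n(k\omega_n)^{2/n}.
\end{equation}
The last number is the value given by $k$ equal round spheres joined by vanishing necks.

The round metric maximizes $\lambda_1$ in its conformal class, by Hersch \cite{H} for $n=2$ and by El Soufi and Ilias \cite{EI0} in general. The exact values known for $k\ge2$ come instead from degenerating metrics. On $\Sp^2$, the second inequality in \eqref{CE} is an equality for all $k$ (Nadirashvili \cite{N} for $k=2$; Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} in general). On $\Sp^n$ it is an equality for $k=2$ (Kim \cite{Ki}, after \cite{GNP,P1}). Round bubbles also account for the higher eigenvalues of $\R P^2$ (Karpukhin \cite{Ka}) and for the second eigenvalue of the torus (see the preprint \cite{Pi}). In higher dimensions, Petrides \cite{P2} gave a criterion for the existence of maximizers. Vinokurov \cite{V} studied the related problem in which only the measure varies, and found singular maximizers on spheres of high dimension.

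The eigenvalues of $g_0$ are the numbers $e_l=l(l+n-1)$, and $e_l$ first occurs at the index
$$k_l=\binom{n+l-1}{n}+\binom{n+l-2}{n};\qquad k_1=1,\quad k_2=n+2,\ \dots$$
By the characterization of critical metrics due to El Soufi and Ilias \cite[Section 4]{EI}, $g_0$ is critical in its conformal class for every $\lambda_{k_l}$. It also meets their necessary condition $\lambda_k=\lambda_{k+1}$ for a local maximum. These results leave two questions open:
\begin{itemize}
\item[(1)] \emph{Can the round metric maximize an eigenvalue other than the first?}
\item[(2)] \emph{How does $\Lambda_k$ grow with $k$, and does this depend on the conformal class?}
\end{itemize}
We give the following answers.
\begin{itemize}
\item \emph{Maximality} (Theorem \ref{main}). For each $l\ge2$ there is $n_0(l)$ such that, for $n\ge n_0(l)$, every metric $g$ conformal to $g_0$ satisfies
$$\lambda_{k_l}(g)\vol(g)^{2/n}\le l(l+n-1)\,\omega_n^{2/n}.$$
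Equality holds only for metrics of constant curvature. In particular, $\Lambda_{n+2}(\Sp^n)=2(n+1)\omega_n^{2/n}$ for all large $n$.
\item \emph{Weyl law} (Theorem \ref{weyl}). For $n\ge3$, the ratio $\Lambda_k(M,[g])/k^{2/n}$ converges to a constant that depends only on $n$.
\end{itemize}
To our knowledge, Theorem \ref{main} gives the first explicit metrics that maximize an eigenvalue $\lambda_k$, $k\ge2$, in a conformal class. A restriction on $n$ is necessary. By \eqref{CE} the inequality fails for $l=2$ when $n=2$ or $3$, and in any fixed dimension it fails for all large $l$ (Corollary \ref{finite}). We do not determine the least $n_0(l)$, and the one given by our proof is very large. Nor do we compute the constant in the Weyl law.

Section 2 identifies $\Lambda_k$ with the best constant in an inequality for Schr\"odinger operators, which allows us to cut a metric into pieces. Section 3 uses this to split any metric whose first eigenvalue is small. Section 4 treats the remaining metrics with polynomial test functions. The mechanism there is that H\"older's inequality lowers the mean energy of the spherical harmonics of degree $l$, while their coupling to lower degrees costs less than this gain, by a factor of about $n$. Section 5 combines the two cases, and Section 6 proves the Weyl law.

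Several ideas are borrowed. The link between eigenvalue maximization and the index of Schr\"odinger operators appears in \cite{GNS}. Removing sparse cuts until a spectral gap appears is familiar from graph theory \cite{KVV}. We also use Cheeger's level set argument \cite{Ch}, averaging over test functions as in Kr\"oger \cite{Kr}, and iterated Poincar\'e inequalities as in \cite{AW}. The scheme of Section 6 resembles that of the Weyl law for the volume spectrum \cite{LMN}.

\section{Conformal eigenvalues and Schr\"odinger operators}

Let $n\ge3$ and $p=2n/(n-2)$. Given a Riemannian $n$-manifold $(\Omega,g)$, not necessarily compact, and a smooth real function $W$ on it, we set
$$Q_{g,W}(u)=\int_\Omega(|du|_g^2-Wu^2)\,v_g .$$
The \emph{index} of this form on $\Omega$ is the largest dimension of a subspace of $C_c^\infty(\Omega)$ on which it is negative definite.

\begin{definition}
For $k\ge0$, $Y_k(\Omega,g)$ is the least $Y\in[0,\infty]$ such that
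$$-Q_{g,W}(u)\le Y\|u\|_{L^p(g)}^2$$
for all $u\in C^\infty_c(\Omega)$ and all $W$ for which the index is at most $k$.
\end{definition}

\begin{lemma}\label{mono}
The number $Y_k(\Omega,g)$ depends only on the conformal class of $g$. If $\Omega$ is an open subset of $\Omega'$, then $Y_k(\Omega,g)\le Y_k(\Omega',g)$.
\end{lemma}

\begin{proof}
For $\tilde g=\phi^{4/(n-2)}g$ we have $\|\phi u\|_{L^p(g)}=\|u\|_{L^p(\tilde g)}$, and integration by parts gives
\begin{equation}\label{cov}
Q_{g,W}(\phi u)=Q_{\tilde g,\tilde W}(u),\qquad \tilde W=\phi^{1-p}(W\phi-\Delta_g\phi).
\end{equation}
This proves the first assertion.

Let $W$ have index at most $k$ on $\Omega$, and let $u\in C_c^\infty(\Omega)$. Choose $\vartheta\in C^\infty_c(\Omega)$ equal to $\pi/2$ near the support of $u$, and extend $W'=W\sin^2\vartheta-|d\vartheta|^2$ by zero to $\Omega'$. For $w\in C_c^\infty(\Omega')$,
$$Q_{g,W'}(w)=Q_{g,W}(w\sin\vartheta)+\int_{\Omega'}|d(w\cos\vartheta)|^2v_g\ge Q_{g,W}(w\sin\vartheta).$$
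So $W'$ has index at most $k$ on $\Omega'$. Since $Q_{g,W'}(u)=Q_{g,W}(u)$, the second assertion follows.
\end{proof}

\begin{proposition}\label{yamabe}
If $M$ is closed and connected, then $Y_k(M,g)=\Lambda_k(M,[g])$ for all $k\ge0$.
\end{proposition}

\begin{proof}
For $g'\in[g]$, the choices $W=\lambda_k(g')$ and $u=1$ give $Y_k(M,g')\ge\lambda_k(g')\vol(g')^{2/n}$. Hence $Y_k\ge\Lambda_k$.

Conversely, let $W$ have index at most $k$. We may assume that the lowest eigenvalue of $\Delta_g-W$ is negative, since otherwise $Q_{g,W}\ge0$. Consider the equation
$$\Delta_g\phi-W\phi+\phi^{p-1}=0.$$
A small multiple of the positive ground state is a subsolution, and a large constant is a supersolution. So there is a smooth positive solution $\phi$, as in the negative case of the Yamabe problem \cite{KW}. For this $\phi$, \eqref{cov} gives $\tilde W=1$. Thus $\lambda_k(\tilde g)\ge1$, and $\vol(\tilde g)^{2/n}\le\Lambda_k$. By H\"older's inequality, for every smooth $w$,
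$$-Q_{g,W}(\phi w)\le\int_Mw^2v_{\tilde g}\le\vol(\tilde g)^{2/n}\|w\|^2_{L^p(\tilde g)}\le\Lambda_k\|\phi w\|_{L^p(g)}^2.\qedhere$$
\end{proof}

\begin{corollary}\label{cut}
Let $\lambda\le\lambda_j(g)$, let $\Omega_1,\dots,\Omega_N$ be disjoint open subsets of $M$, and let $j_i$ be the index of $Q_{g,\lambda}$ on $\Omega_i$. Then $\sum j_i\le j$. Moreover, every Lipschitz function $\chi:M\to[0,1]$ vanishing outside $\Omega_i$ satisfies
$$-Q_{g,\lambda}(\chi)\le\Lambda_{j_i}(M,[g])\vol(\Omega_i)^{1-2/n}.$$
\end{corollary}

\begin{proof}
Functions with disjoint supports are orthogonal for $Q_{g,\lambda}$, whose index on $M$ is at most $j$. The function $\chi$ is a limit in $H^1$, hence in $L^p$, of elements of $C^\infty_c(\Omega_i)$. Apply Lemma \ref{mono} and Proposition \ref{yamabe}.
\end{proof}

\section{Conformal metrics with a small first eigenvalue}

In Sections 3 and 4, all metrics are of the form $g=\rho^2g_0$ on $\Sp^n$ and have volume $\omega_n$. Let $\sigma$ be the round probability measure, let $\nabla$ be the round gradient, and put
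$$\mu=\rho^n\sigma,\qquad\nu=\rho^{n-2}\sigma,\qquad Q_\lambda(u)=\int|\nabla u|^2d\nu-\lambda\int u^2d\mu .$$
Then $\mu$ is a probability measure and $Q_\lambda=\omega_n^{-1}Q_{g,\lambda}$. We also put
$$L_j=\sup_g\lambda_j(g)=\omega_n^{-2/n}\Lambda_j(\Sp^n),\qquad s=(\log n)^{-2}.$$

\begin{definition}
The metric $g$ is \emph{well connected} if $\lambda_1(g)\ge s^2n$. We denote by $\Gamma_j$ the supremum of $\lambda_j(g)$ over well connected metrics.
\end{definition}

The round metric is well connected, so $\Gamma_j\ge n$ for $j\ge1$.

\begin{proposition}\label{split}
Let $n$ be larger than an absolute constant. If $g$ is not well connected and $\lambda_j(g)\ge n$, then
$$\lambda_j(g)\le\max\big\{(1+3e^{-\sqrt n})L_{j-1},\ (1+10s)L_{\lfloor j/2\rfloor}\big\}.$$
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_j(g)$, so that $\lambda_1(g)<s^2\lambda$. Choose a first eigenfunction whose positive part $u$ satisfies $\mu\{u>0\}\le1/2$. Then $\int|\nabla u|^2d\nu=\lambda_1(g)\int u^2d\mu$. For $t>0$, let $A_t=\{te^{-s}<u<te^s\}$ and
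$$c(t)=\mu(A_t)+\frac1{\lambda s^2}\int_{A_t}\frac{|\nabla u|^2}{u^2}\,d\nu .$$
By Fubini's theorem,
\begin{align*}
\int_0^\infty c(t)\,2t\,dt&=2\sinh(2s)\Big(1+\frac{\lambda_1(g)}{\lambda s^2}\Big)\int u^2d\mu\\
&<9s\int u^2d\mu=9s\int_0^\infty\mu\{u>t\}\,2t\,dt .
\end{align*}
So for some $t$ the number $\varepsilon=\mu\{u>t\}$ satisfies $c(t)<9s\varepsilon$. In particular $0<\varepsilon\le1/2$.

Let $\Omega_1=\{u>t\}$ and $\Omega_2=\{u<t\}$. Let $\chi_i$ be equal to $\min\{1,|\log(u/t)|/s\}$ on $\Omega_i$ and to $0$ elsewhere, with the value $\chi_2=1$ where $u=0$. These functions are Lipschitz, and
$$-Q_\lambda(\chi_1)\ge\lambda(\varepsilon-c(t)),\qquad-Q_\lambda(\chi_2)\ge\lambda(1-\varepsilon-c(t)).$$
Corollary \ref{cut} gives integers $j_1+j_2\le j$ such that
$$L_{j_1}\ge\lambda(1-9s)\varepsilon^{2/n},\qquad L_{j_2}\ge\lambda(1-9s)(1-\varepsilon)^{2/n},\qquad L_{j_2}\ge\lambda(1-2\varepsilon).$$
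Since $L_0=0$, we have $j_1\ge1$.

If $\varepsilon\le e^{-\sqrt n}$, the third inequality gives $\lambda\le(1+3e^{-\sqrt n})L_{j-1}$. Otherwise, one of $j_1,j_2$ is at most $j/2$, and the first two inequalities give
$$\lambda\le(1-9s)^{-1}e^{2/\sqrt n}L_{\lfloor j/2\rfloor}\le(1+10s)L_{\lfloor j/2\rfloor}.\qedhere$$
\end{proof}

\section{Well connected metrics}

Fix $l\ge2$ and write $k=k_l$. The letter $C$ denotes constants depending only on $l$, and $K$ denotes quantities of the form $C(\log n)^C$. Their values may change from line to line. Throughout, $n$ is large in terms of $l$.

Let $H_d$ be the space of spherical harmonics of degree $d$, let $N_d=\dim H_d$, and let $P_d=H_0\oplus\dots\oplus H_d$. Then $k=\dim P_{l-1}$, and $N_d\sim n^d/d!$ as $n\to\infty$. Unlabelled norms are those of $L^2(\sigma)$. We use three standard facts.
\begin{itemize}
\item[(a)] For an orthonormal basis $(\phi_i)$ of $H_d$, one has $\sum\phi_i^2\equiv N_d$ and $\sum|\nabla\phi_i|^2\equiv e_dN_d$.
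\item[(b)] For $q\in H_d$ and $r\ge2$, one has $\|q\|_{L^r(\sigma)}\le(r-1)^{d/2}\|q\|$ (Beckner \cite{B}).
\item[(c)] If $F$ is $A$-Lipschitz on $\Sp^n$, then
$$\sigma\Big\{\Big|F-\int F\,d\sigma\Big|>t\Big\}\le2e^{-(n-1)t^2/(2A^2)}$$
(concentration of measure, see \cite{L}).
\end{itemize}

In this section $g$ is well connected. By Hersch's lemma \cite{H}, after pulling back by a conformal diffeomorphism we may assume that $\int x\,d\mu=0$. The basic quantity is the defect in H\"older's inequality,
$$\delta=1-\nu(\Sp^n)\ge0,$$
which vanishes only if $\rho\equiv1$.

We record three inequalities. If $q$ is smooth on $\R^{n+1}$ and $D$ is the Euclidean derivative, then
\begin{equation}\label{poin}
\int q^2d\mu\le\Big(\int q\,d\mu\Big)^2+\frac1{s^2n}\int|Dq|^2d\nu .
\end{equation}
Comparing $\rho^2$ with $1$ and with $1/2$ gives
\begin{equation}\label{comp}
\nu\le\mu+\sigma,\qquad\nu\le2\mu+2^{1-n/2}\sigma .
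\end{equation}
Finally, for a set $S$ with $\mu(S)>0$ we have $\nu(S)\le\mu(S)^{1-2/n}\sigma(S)^{2/n}$ and $\nu(S^c)\le(1-\frac2n)\mu(S^c)+\frac2n$. Adding these,
\begin{equation}\label{gain}
\delta\ge\mu(S)\Big(1-\frac2n-\Big(\frac{\sigma(S)}{\mu(S)}\Big)^{2/n}\Big).
\end{equation}

\begin{lemma}\label{crude}
One has $(1-K/n)\lambda_k(g)\le(1-\delta)e_l$.
\end{lemma}

\begin{proof}
Let $M_d=\int x^{\otimes d}d\mu$, so that $M_0=1$ and $M_1=0$. Applying \eqref{poin} to linear functions, we get for $d\ge2$
$$|M_d|^2=\iint\langle x,y\rangle^d\,d\mu\,d\mu\le\iint\langle x,y\rangle^2\,d\mu\,d\mu\le\frac1{s^2n}.$$

For a symmetric $l$-tensor $B$, let $q_B(x)=\langle B,x^{\otimes l}\rangle$. We have $|D^iq_B|\le l!\,|B|$ on the sphere, and
$$\int D^iq_B\,d\mu=\frac{l!}{(l-i)!}\,B\cdot M_{l-i},$$
where the dot denotes contraction. Put $\kappa=2/(s^2n)$. Apply \eqref{poin} and the second inequality of \eqref{comp} successively to $q_B,Dq_B,\dots,D^{l-1}q_B$. This gives
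$$G(B):=\int q_B^2\,d\mu\le C\sum_{i=0}^l\kappa^i|B\cdot M_{l-i}|^2+C2^{-n/2}|B|^2 .$$
The term $i=l$ and the last term together are at most $Kn^{-l}|B|^2$. The term $i=l-1$ vanishes. For $i\le l-2$, the quadratic form $\kappa^i|B\cdot M_{l-i}|^2$ has trace at most $\kappa^i(n+1)^i|M_{l-i}|^2\le K/n$. Since $k\le Cn^{l-1}$, the sum of the $k$ largest eigenvalues of $G$ is at most $K/n$.

Let $(B_\alpha)$ be an orthonormal basis of symmetric tensors and let $u_\alpha=q_{B_\alpha}$. From $\sum u_\alpha(x)u_\alpha(y)=\langle x,y\rangle^l$ we get $\sum u_\alpha^2=1$ and $\sum|\nabla u_\alpha|^2=ln$. Let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto the span of eigenfunctions for $\lambda_0(g),\dots,\lambda_{k-1}(g)$. It has rank $k$, so Ky Fan's inequality gives $\sum\|\Pi u_\alpha\|^2_{L^2(\mu)}\le K/n$. Therefore
$$ln(1-\delta)=\sum_\alpha\int|\nabla u_\alpha|^2d\nu\ge\lambda_k(g)\Big(1-\frac Kn\Big),$$
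and $ln\le e_l$.
\end{proof}

The next result will rule out metrics that split into two substantial pieces.

\begin{proposition}\label{half}
There is $c>0$, depending only on $l$, such that $\Gamma_{\lfloor k/2\rfloor}\le(1-c)e_l$.
\end{proposition}

\begin{proof}
Put $d=l-1$. First choose $t\in(0,1/6)$, and then $c>0$, so small that
\begin{equation}\label{choice}
\frac{1+12t}{1-6t}<(1-c)\frac l{l-1},\qquad c<t\big(1-e^{-t^2/(4d^2)}\big).
\end{equation}
Suppose that $\lambda_{\lfloor k/2\rfloor}(g)\ge\lambda:=(1-c)e_l$. By Lemma \ref{crude}, $\delta\le c+K/n$.

The form $Q_\lambda$ has index at most $k/2$, and $k/N_d\to1$. So $Q_\lambda\ge0$ on a subspace $E\subset H_d$ with $\beta:=\dim E/N_d\ge1/3$. For an $L^2(\sigma)$-orthonormal basis $(\phi_i)$ of $E$, set
$$b=\frac1{N_d}\sum\phi_i^2,\qquad b'=\frac1{e_dN_d}\sum|\nabla\phi_i|^2 .$$
Then
\begin{equation}\label{bb}
\lambda\int b\,d\mu\le e_d\int b'\,d\nu .
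\end{equation}
By (a), $b$ and $b'$ take values in $[0,1]$, and both have $\sigma$-mean $\beta$. They are polynomials of degree at most $2d$, so Bernstein's inequality on great circles shows that they are $2d$-Lipschitz. Let $S$ be the set where $|b-\beta|>t$ or $|b'-\beta|>t$. By (c), $\sigma(S)\le4e^{-(n-1)t^2/(8d^2)}$.

If $\mu(S)>t$, then \eqref{gain} gives $\delta\ge t(1-e^{-t^2/(4d^2)})-o(1)$ as $n\to\infty$, which contradicts the second inequality of \eqref{choice}. So $\mu(S)\le t$, and $\nu(S)\le3t$ by \eqref{comp}. Now \eqref{bb} gives $\lambda(\beta-2t)\le e_d(\beta+4t)$. Since $\beta\ge1/3$ and $e_l/e_d\ge l/(l-1)$, this contradicts the first inequality of \eqref{choice}.
\end{proof}

We now turn to metrics for which $\lambda_k$ is at least $e_l-1$. Let $f_d$ and $h_d$ be the components in $H_d$ of
$$f=\rho^n-1,\qquad h=\rho^{n-2}-1 .$$
Our normalizations give $f_0=f_1=0$.

\begin{lemma}\label{moments}
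Assume that $\lambda_k(g)\ge e_l-1$. Then:
\begin{enumerate}
\item[i)] $\|q\|_{L^2(\mu)}\le K\|q\|$ for all $q\in P_{2l}$;
\item[ii)] $\|f_d\|^2\le Kn\delta$ and $\|f_d-h_d\|^2\le K\delta$ for $d\le2l$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{crude}, $\delta\le K/n$.

i) It suffices to treat $q\in H_d$ with $\|q\|=1$, by induction on $d\le2l$. The case $d=0$ is trivial. View $q$ as a homogeneous harmonic polynomial. Its partial derivatives belong to $H_{d-1}$, and $\int|Dq|^2d\sigma=e_d+d^2\le Cn$. By \eqref{poin}, \eqref{comp} and the induction hypothesis, the variance $V$ of $q$ with respect to $\mu$ is at most $K$.

It remains to bound $m=\int q\,d\mu$, and we may assume that $m^2>8V$. By Chebyshev's inequality, the set $S=\{|q|\ge|m|/2\}$ has $\mu(S)\ge1/2$. Then \eqref{gain} gives $(2\sigma(S))^{2/n}\ge1-K/n$. Hence $\sigma(S)\ge e^{-r}$ for some $r$ with $2\le r\le K$. By Markov's inequality and (b),
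$$|m|\le2e\|q\|_{L^r(\sigma)}\le2e\,r^{d/2}\le K .$$

ii) Put $\gamma=n/2\ge2$ and
$$\varphi(t)=\Big(1-\frac1\gamma\Big)t^\gamma-t^{\gamma-1}+\frac1\gamma=(\gamma-1)\int_1^tr^{\gamma-2}(r-1)\,dr .$$
Then $\delta=\int\varphi(\rho^2)\,d\sigma$. For all $t>0$,
\begin{equation}\label{phi}
\gamma\varphi(t)\ge(t^{\gamma/2}-1)^2,\qquad2\varphi(t)\ge t^{\gamma-2}(t-1)^2 .
\end{equation}
The first inequality follows from $t^{\gamma-1}\le(1-\frac2\gamma)t^\gamma+\frac2\gamma t^{\gamma/2}$. For $t\le1$, the second follows from the integral formula for $\varphi$. For $t\ge1$, the derivative of its right side is at most $\gamma t^{\gamma-2}(t-1)\le2\varphi'(t)$, and both sides vanish at $t=1$.

By \eqref{phi} and the Cauchy--Schwarz inequality, for $q\in H_d$,
\begin{align*}
\Big|\int qf\,d\sigma\Big|&\le\|\rho^{n/2}-1\|\,\|q(\rho^{n/2}+1)\|\le\sqrt{n\delta/2}\,\big(\|q\|_{L^2(\mu)}+\|q\|\big),\\
\Big|\int q(f-h)\,d\sigma\Big|&\le\|\rho^{n/2-2}(\rho^2-1)\|\,\|q\rho^{n/2}\|\le\sqrt{2\delta}\,\|q\|_{L^2(\mu)} .
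\end{align*}
We conclude by i).
\end{proof}

For $\lambda\in[e_l-1,e_l]$, write $Q_\lambda=Q^0+R$, where $Q^0$ is the same form for the round metric and
$$R(u,w)=\int\big(h\,\langle\nabla u,\nabla w\rangle-\lambda f\,uw\big)\,d\sigma .$$
Traces, eigenvalues and Hilbert--Schmidt norms of forms on $P_l$ will be taken with respect to $L^2(\sigma)$.

\begin{lemma}\label{HS}
Assume that $\lambda_k(g)\ge e_l-1$. Then the restriction of $R$ to $P_l\times P_{l-1}$ has squared Hilbert--Schmidt norm at most $Kn^{l+1}\delta$.
\end{lemma}

\begin{proof}
Fix $a\le l$ and $b\le l-1$. For $u\in H_a$ and $w\in H_b$, we have
$$2\langle\nabla u,\nabla w\rangle=(e_a+e_b)uw-\Delta_{g_0}(uw).$$
The product $uw$ has components only in degrees $d\le a+b$ with $a+b-d$ even. Summing over these $d$,
$$R(u,w)=\sum_d\int F_d\,uw\,d\sigma,\qquad F_d=\tfrac12(e_a+e_b-e_d)h_d-\lambda f_d\in H_d .$$
By Lemma \ref{moments} ii) and $f_0=f_1=0$,
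$$\|F_d\|^2\le Kn^2\delta\quad(d\le1),\qquad\|F_d\|^2\le Kn^3\delta\quad(d\ge2).$$

Let $Z_d(x,y)$ be the reproducing kernel of $H_d$. Let $u$ and $w$ run over orthonormal bases of $H_a$ and $H_b$. The Funk--Hecke formula gives
$$\sum_{u,w}\Big(\int F_d\,uw\,d\sigma\Big)^2=\iint F_d(x)F_d(y)\,(Z_aZ_b)(x,y)\,d\sigma\,d\sigma=\zeta\,\|F_d\|^2,$$
where $\zeta=N_d^{-1}\int(Z_aZ_bZ_d)(x_0,y)\,d\sigma(y)$ for any point $x_0$. Since $\|Z_d(x_0,\cdot)\|^2=N_d$, H\"older's inequality with exponents $4,4,2$ and (b) yield
$$\zeta\le C(N_aN_b/N_d)^{1/2}\le Cn^{(a+b-d)/2}.$$
The exponent $(a+b-d)/2$ is an integer and $a+b\le2l-1$. So it is at most $l-1$ for $d\le1$, and at most $l-2$ for $d\ge2$. In both cases $\zeta\|F_d\|^2\le Kn^{l+1}\delta$. The number of triples $(a,b,d)$ depends only on $l$.
\end{proof}

\begin{proposition}\label{fine}
One has $\Gamma_{k-1}\le e_l-n^{-l}$. Moreover, a well connected metric with $\lambda_k(g)\ge e_l$ is the pull-back of $g_0$ by a conformal diffeomorphism.
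\end{proposition}

\begin{proof}
Let $j\le k$ and $\tau\in[0,1]$, and suppose that $\lambda_j(g)\ge\lambda:=e_l-\tau$. Then Lemmas \ref{moments} and \ref{HS} apply, and $Q_\lambda$ has index at most $j$.

Let $P'\subset P_{l-1}$ be spanned by the eigenvectors of $Q_\lambda|_{P_{l-1}}$ with eigenvalue at most $-n/2$, and let $r$ be its codimension in $P_{l-1}$. On $P_{l-1}$ we have $Q^0\le e_{l-1}-\lambda\le-n$. So $R\ge n/2$ on the orthogonal complement of $P'$ in $P_{l-1}$, and Lemma \ref{HS} gives
\begin{equation}\label{r}
r\le Kn^{l-1}\delta .
\end{equation}

On $P'\oplus H_l$, write $Q_\lambda$ in block form
$$\begin{pmatrix}-A&B^*\\B&E\end{pmatrix},\qquad A\ge n/2 .$$
Since $Q^0$ is block diagonal, $B$ comes from $R$ alone, and $\|B\|_{HS}^2\le Kn^{l+1}\delta$. Let $T=E+BA^{-1}B^*$ be the Schur complement. The index of the block matrix is $k-r+\operatorname{ind}T$, so
\begin{equation}\label{ind}
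0\le\operatorname{ind}T\le r-(k-j).
\end{equation}
By Lemma \ref{moments} i), $T\ge E\ge-Kn$. Together with \eqref{r} and \eqref{ind}, this gives
$$\tr T\ge-Kn\,r\ge-Kn^l\delta .$$
On the other hand, (a) gives $\tr E=N_l\big(e_l(1-\delta)-\lambda\big)=N_l(\tau-e_l\delta)$. Hence
$$\tr T\le N_l(\tau-e_l\delta)+\frac2n\|B\|^2_{HS}\le N_l(\tau-e_l\delta)+Kn^l\delta .$$
Thus $N_le_l\delta\le N_l\tau+Kn^l\delta$. Since $N_le_l\ge n^{l+1}/C$, we obtain
$$\delta\le2\tau/e_l .$$

If $\tau=0$, then $\delta=0$ and $\rho\equiv1$. This is the second assertion. If $\tau=n^{-l}$, then \eqref{r} gives $r<1$, and \eqref{ind} forces $j=k$. So no well connected metric has $\lambda_{k-1}(g)\ge e_l-n^{-l}$.
\end{proof}

\section{Maximality of the round metric}

We can now put the two cases together.

\begin{theorem}\label{main}
For every $l\ge2$ there is $n_0(l)$ with the following property. If $n\ge n_0(l)$ and $g$ is a smooth metric on $\Sp^n$ conformal to $g_0$, then
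$$\lambda_{k_l}(g)\vol(g)^{2/n}\le l(l+n-1)\,\omega_n^{2/n}.$$
Equality holds if and only if $g$ is a constant multiple of the pull-back of $g_0$ by a conformal diffeomorphism.
\end{theorem}

\begin{proof}
We keep the notation of Sections 3 and 4, and put $\eta=1+3e^{-\sqrt n}$. By Proposition \ref{split} and the bound $\Gamma_j\ge n$,
\begin{equation}\label{rec}
L_j\le\max\big\{\Gamma_j,\ \eta L_{j-1},\ (1+10s)L_{\lfloor j/2\rfloor}\big\}\qquad(j\ge1).
\end{equation}
The sequence $\Gamma_j$ is nondecreasing and $L_0=0$. So induction gives
$$L_j\le\eta^j(1+10s)^{\log_2j}\,\Gamma_j .$$
For $j\le k\le Cn^{l-1}$, the factor in front of $\Gamma_j$ tends to $1$ as $n\to\infty$, because $s\log n\to0$. Proposition \ref{half} then shows that, for large $n$,
\begin{equation}\label{one}
(1+10s)L_{\lfloor k/2\rfloor}\le(1-c/2)e_l\le e_l-n^{-l}.
\end{equation}

For $j\le k-1$, the first and third terms in \eqref{rec} are at most $e_l-n^{-l}$, by Proposition \ref{fine} and \eqref{one}. A second induction gives $L_j\le\eta^j(e_l-n^{-l})$ for these $j$. Since $\eta^k-1$ decays faster than any power of $n$,
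\begin{equation}\label{two}
\eta L_{k-1}\le\eta^k(e_l-n^{-l})<e_l .
\end{equation}

Now let $g$ have volume $\omega_n$ and satisfy $\lambda_k(g)\ge e_l$. By Proposition \ref{split}, \eqref{one} and \eqref{two}, $g$ must be well connected. By Proposition \ref{fine}, it is the pull-back of $g_0$ by a conformal diffeomorphism. Conversely, these metrics have $\lambda_k=e_l$.
\end{proof}

Taking $u=1$ in Proposition \ref{yamabe}, we obtain a sharp bound for Schr\"odinger operators whose potentials may change sign.

\begin{corollary}
Let $n\ge n_0(l)$, and let $W$ be a smooth real function on $\Sp^n$ with mean value greater than $l(l+n-1)$. Then $\Delta_{g_0}-W$ has more than $k_l$ negative eigenvalues.
\end{corollary}

The constant potential $W=l(l+n-1)$ shows that the threshold cannot be lowered.

\section{Growth of the conformal eigenvalues}

Let $n\ge3$ be arbitrary. By Korevaar's theorem \cite{Ko}, the number
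$$a(n)=\sup_{k\ge1}\,k^{-2/n}\Lambda_k(\Sp^n)$$
is finite.

\begin{lemma}\label{super}
For every nonempty open set $U\subset\R^n$, with the Euclidean metric, $Y_k(U)=\Lambda_k(\Sp^n)$. Moreover, $k^{-2/n}\Lambda_k(\Sp^n)\to a(n)$.
\end{lemma}

\begin{proof}
Lemma \ref{mono} and Proposition \ref{yamabe} give $Y_k(U)\le\Lambda_k(\Sp^n)$. Smooth functions vanishing near a given point are dense in $H^1(\Sp^n)$. Each of them is supported in a proper round ball, which is conformal to a ball contained in $U$. Restricting a potential to such a ball does not increase its index. This gives the reverse inequality.

Take disjoint balls $U_1,U_2$, integers $j_1,j_2\ge1$, and numbers $0<t_i<\Lambda_{j_i}(\Sp^n)$. On $U_i$ there are a potential of index at most $j_i$ and a function $u_i$ with $-Q(u_i)\ge t_i\|u_i\|_{L^p}^2$. Normalize so that $\|u_i\|_{L^p}^p=t_i^{n/2}$. On $U_1\cup U_2$ the index is at most $j_1+j_2$, and testing with $u_1+u_2$ gives
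$$\Lambda_{j_1+j_2}(\Sp^n)^{n/2}\ge t_1^{n/2}+t_2^{n/2}.$$
So the sequence $\Lambda_k(\Sp^n)^{n/2}$ is superadditive, and Fekete's lemma applies.
\end{proof}

\begin{theorem}\label{weyl}
For every closed connected Riemannian manifold $(M,g)$ of dimension $n\ge3$,
$$\lim_{k\to\infty}k^{-2/n}\Lambda_k(M,[g])=a(n).$$
\end{theorem}

\begin{proof}
The lower bound follows from \eqref{CE} and Lemma \ref{super}.

For the upper bound, fix $L>1$. Choose $r_0>0$ such that each $g$-ball of radius $3r_0$ lies in a chart whose Euclidean metric $g_E$ satisfies $L^{-1}g_E\le g\le Lg_E$. Cover $M$ by balls $B(x_i,r_0)$, $1\le i\le N$. Let $g'=\rho^2g$ satisfy $\lambda_k(g')=1$, and put $v=\vol(g')$ and $\varepsilon=v^{-1/n}$. For $r\in[r_0,2r_0]$, define
$$\Omega_i=B(x_i,r)\setminus\bigcup_{j<i}\overline{B}(x_j,r),\qquad\chi(x)=\min\Big\{1,\ \min_j\frac{|d_g(x,x_j)-r|}{\varepsilon}\Big\}.$$
The open sets $\Omega_i$ are disjoint, and $\chi$ vanishes outside their union.

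For each $x$, the set of $r$ with $\chi(x)<1$ has measure at most $2N\varepsilon$. Also $|d\chi|_g\le1/\varepsilon$, and $\int\rho^{n-2}v_g\le v^{1-2/n}\vol(g)^{2/n}$. Averaging over $r$, we find a value for which
\begin{equation}\label{cost}
\int_M\big(1-\chi^2+|d\chi|_{g'}^2\big)v_{g'}\le C_0\,v^{1-1/n},
\end{equation}
where $C_0$ depends only on $g$ and $L$.

Let $j_i$ be the index of $Q_{g',1}$ on $\Omega_i$, so that $\sum j_i\le k$. Let $v_i$ be the $g'$-volume of $\Omega_i$. On $\Omega_i$, the metric $\hat g=\rho^2g_E$ satisfies
$$Q_{g',1}\le L^{n/2+1}Q_{\hat g,\beta},\qquad\beta=L^{-n-1}.$$
Hence $Q_{\hat g,\beta}$ has index at most $j_i$ there. By Lemmas \ref{mono} and \ref{super}, $Y_{j_i}(\Omega_i,\hat g)\le a(n)j_i^{2/n}$. Apply this to the restriction of $\chi$ to $\Omega_i$ and return to the metric $g'$. With $\kappa=L^{2n+2}$, we get
$$\int_{\Omega_i}\big(\chi^2-\kappa|d\chi|^2_{g'}\big)v_{g'}\le\kappa\,a(n)\,j_i^{2/n}v_i^{1-2/n}.$$
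Summing over $i$, and using H\"older's inequality and \eqref{cost},
$$v^{2/n}\le\kappa\,a(n)k^{2/n}+\kappa\,C_0\,v^{1/n}.$$
Therefore $\Lambda_k(M,[g])^{1/2}\le(\kappa\,a(n))^{1/2}k^{1/n}+\kappa C_0$. Let $k\to\infty$, and then $L\to1$.
\end{proof}

Finally, the threshold $n_0(l)$ in Theorem \ref{main} has to tend to infinity with $l$.

\begin{corollary}\label{finite}
For fixed $n\ge3$, the round metric maximizes $\lambda_{k_l}$ among conformal metrics of the same volume for only finitely many $l$.
\end{corollary}

\begin{proof}
We have $k_l=(2l+n-2)\,l(l+1)\cdots(l+n-2)/n!$. Hence, as $l\to\infty$,
$$\frac{e_l^{n/2}}{k_l}=\frac{n!}2\Big(1+\frac n{2l}+O(l^{-2})\Big).$$
Some of these ratios exceed their limit, so $a(n)^{n/2}>n!\,\omega_n/2$. By Lemma \ref{super}, $\Lambda_{k_l}(\Sp^n)^{n/2}/k_l$ tends to $a(n)^{n/2}$, whereas $\omega_ne_l^{n/2}/k_l$ tends to $n!\,\omega_n/2$.
\end{proof}

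\end{document}
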